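\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\hh}{\widehat{h}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mass}{mass}

\title[The dynamical Lehmer conjecture for unicritical polynomials]{The dynamical Lehmer conjecture for unicritical polynomials over function fields via power sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the dynamical Lehmer conjecture for non-isotrivial unicritical polynomials over function fields of curves in characteristic zero.
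More precisely, if $K$ is such a field and $c\in K$ is non-constant, then every algebraic point $x$ with infinite orbit under $X^d+c$ has canonical height at least $d^{-5}/[K(x):K]$.
The dependence on the degree of $x$ is optimal, and the constant depends neither on $K$ nor on $c$.
We attach weights to the conjugates of a point of small height and determine their first non-vanishing power sum by means of a Jensen inequality on a tree of non-archimedean discs.
It turns out that this power sum can always be cancelled by preperiodic points, and repeating the cancellation forces the height to vanish.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The purpose of this paper is to bound the canonical height of a wandering point from below, with the optimal dependence on its degree, for the polynomials $X^d+c$ over a function field of characteristic zero.
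Here a point is \textit{wandering} if its forward orbit is infinite, and \textit{preperiodic} otherwise.

Let $f$ be a rational function of degree $d\geq2$ over a number field $K$, and let $\hh_f$ be the canonical height of Call and Silverman (\cite{CS93}).
The dynamical Lehmer conjecture (\cite[Conjecture 3.25]{Sil07}, \cite[Conjecture 15.2]{BIJ19}) predicts that there is a constant $C=C(f,K)>0$ such that
\begin{equation}\label{eq:Lehmer}
\hh_f(x)\geq\frac{C}{[K(x):K]}
\end{equation}
for every wandering algebraic point $x$.
For $f=X^d$ this is Lehmer's problem on the Mahler measure (\cite{Leh33}), and for Latt\`es maps it is the corresponding problem on elliptic curves.
We study the form of the conjecture in which $K$ is a function field and $f$ is non-isotrivial.

\subsubsection{The function-field setting}

Fix an algebraically closed field $k$ of characteristic zero, and let $K$ be the function field of a smooth projective curve over $k$.
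For a finite extension $L$ of $K$ and $x\in L$, we write $\deg_Lx$ for the number of poles of $x$ on the curve with function field $L$, counted with multiplicity.
Given a polynomial $f\in K[X]$ of degree $d\geq2$ with iterates $f^n$, the \textit{canonical height} of $x$ is
\[
\hh_f(x):=\frac{1}{[L:K]}\lim_{n\to\infty}\frac{\deg_Lf^n(x)}{d^n}.
\]
It does not depend on $L$ and satisfies $\hh_f(f(x))=d\,\hh_f(x)$.
We call $f$ \textit{isotrivial} if it is conjugate to an element of $k[X]$ by an affine map over an algebraic closure $K^{\mathrm{alg}}$, and \textit{unicritical} if $f'$ has only one root.

\subsubsection{Earlier lower bounds}

In this paragraph and the next subsection we write $\delta:=[K(x):K]$.
Over number fields, Dobrowolski (\cite{Dob79}) proved \eqref{eq:Lehmer} for $X^d$ up to a factor $(\log\log\delta/\log\delta)^3$.
Baker (\cite{Bak06}) showed for every $f$ that a field of degree $\delta$ contains only $O(\delta\log 2\delta)$ points of height less than $C/\delta$.
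Building on Dimitrov's proof of the Schinzel--Zassenhaus conjecture (\cite{Dim19}), Habegger and Schmidt (\cite{HS24,HS26}) obtained the bound $C/\delta^2$ for certain postcritically finite polynomials of prime-power degree.
Recently, Mello (\cite{Mel26}) obtained $\delta^{-1-o(1)}$ for polynomials that lift a Frobenius map, such as $X^2+c$ with $c$ an algebraic integer.

Over function fields, Benedetto (\cite{Ben05}) proved that wandering points of a non-isotrivial polynomial have positive height.
Baker (\cite{Bak09}) extended this to rational functions and showed that these heights are bounded away from zero in each fixed finite extension.
The bound $C/\delta^2$ is known for non-isotrivial elliptic curves (\cite{Sil24}, following \cite{HiS90}), and Denis (\cite{Den92}) proved a bound of Dobrowolski type for the Carlitz module.
For $X^d+c$, Doyle and Poonen (\cite{DP20}) bounded the number of preperiodic points of given degree.
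As for wandering points of this family, we know of no published lower bound which is polynomial in $1/\delta$.

\subsection{Power sums of weighted conjugates}

\subsubsection{Difficulty in reaching the optimal bound}

The arguments of \cite{Dob79,Den92,HS24,HS26,Mel26} all start from a congruence provided by a Frobenius map, and the places of our field $K$ provide none, since their residue field has characteristic zero.
Moreover, an estimate of a discriminant or of a Vandermonde determinant carries an error of order $\delta\log\delta$, which is too large for \eqref{eq:Lehmer}.
We therefore use an argument in which the number of conjugates plays no role.

\subsubsection{The idea of the proof}

One reduces at once to $f=X^d+t$ over $k(t)$ and to a point $x$ which is integral over $k[t]$.
We give the weight $\zeta^a$ to the conjugates of $\zeta x$, where $\zeta$ runs through the $d$-th roots of unity and $1\leq a\leq d-1$.
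The weighted power sums are polynomials in $t$.
The main point (Theorem \ref{Thm:order}) is that, if $\delta\,\hh_f(x)$ is small, then the first non-vanishing power sum is a constant and its index has the form $a(d^n-1)$.
The roots of the polynomials $f^n(X)-\zeta X$ produce exactly these indices.
As they are preperiodic, we can use them to cancel one power sum after another without increasing the height.
In the limit no polynomial distinguishes the weighted conjugates from weighted preperiodic points, and this forces $\hh_f(x)=0$.

The comparison of a polynomial with a symmetric image of it, through the first non-trivial coefficient of their quotient, goes back to Smyth's theorem on non-reciprocal algebraic integers (\cite{Smy71}).
The successive cancellation is modelled on the classical expansion of a power series as a product $\prod_n(1-X^n)^{c_n}$.
Our local estimates rest on the non-archimedean Poisson--Jensen formula (see \cite{BR10}); we need it only for rational functions, and we prove what we use.

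\subsection{The main result}

Our main result is \eqref{eq:Lehmer} for $X^d+c$, with an explicit constant.

\begin{Theorem}\label{Thm:main}
Let $K$ be the function field of a curve over an algebraically closed field $k$ of characteristic zero.
Take $d\geq2$ and $c\in K\setminus k$, and put $f:=X^d+c$.
Then every wandering point $x\in K^{\mathrm{alg}}$ satisfies
\[
\hh_f(x)\geq\frac{1}{d^{5}\,[K(x):K]}.
\]
\end{Theorem}

The conjecture follows for every non-isotrivial unicritical polynomial over $K$, and in particular for every non-isotrivial quadratic polynomial, with $C=1/32$ (Corollary \ref{Cor:unicritical}).

The dependence on the degree cannot be improved.
Indeed, take $K=k(t)$ and $c=t$.
Then $\hh_f(0)=1/d$, so a root of $f^n(X)$ has height $d^{-n-1}$ and degree at most $d^n$.
Hence the best constant in Theorem \ref{Thm:main} lies between $d^{-5}$ and $d^{-1}$.
We prove nothing about number fields, or about polynomials with several finite critical points.

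\subsection{Organization of the paper}

Section \ref{Sec:review} describes the dynamics of $X^d+t$ at the infinite place and expresses the height through the escape rate.
In Section \ref{Sec:weights}, we introduce weight functions, give the two examples that we need, and attach a rational function to each weight function.
Section \ref{Sec:Jensen} proves a lower bound of Jensen type for this rational function, with an error controlled by the height.
In Section \ref{Sec:order}, we use it to determine the first non-vanishing power sum.
Theorem \ref{Thm:main} and its consequences are derived in Section \ref{Sec:conclusions}.

\section{A brief review of the dynamics of $X^d+t$ at the infinite place}\label{Sec:review}

This section collects standard facts on the filled Julia set and on the canonical height in the explicit form used later.
Until the proof of Theorem \ref{Thm:main}, we put $F:=k(t)$ and $f:=X^d+t$, and we write $\mu_d\subset k$ for the group of $d$-th roots of unity.

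Let $\Omega$ be the field of Puiseux series in $1/t$ over $k$, which is an algebraic closure of $k((1/t))$.
Choose $s\in\Omega$ with $s^d=-t$, and put $E:=k((1/s))$.
We normalize the absolute value of $\Omega$, which is trivial on $k$, by $\log|s|=1$.
Thus $\log|E^\times|=\mathbb{Z}$, and
\begin{equation}\label{eq:polynomial}
\log|y|=d\deg_ty\qquad(0\neq y\in k[t]).
\end{equation}

By a \textit{disc} we mean a set $D=\{z\in\Omega\mid|z-z_0|\leq|b|\}$ with $z_0\in\Omega$ and $b\in\Omega^\times$.
Two discs are either nested or disjoint.
We call $w=(X-z_0)/b$ a \textit{coordinate} on $D$.
The fibres of the reduction map $D\to k$, $z\mapsto\overline{w(z)}$, are the \textit{residue classes} of $D$.
A disc strictly contained in $D$ lies in a single residue class.

The \textit{Gauss norm} $\|\cdot\|_D$ is the non-archimedean absolute value on $\Omega(X)$ which extends $|\cdot|$ and satisfies $\|X-z\|_D=\max(|b|,|z-z_0|)$.
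If $\|H\|_D=1$, then $H$ has a non-zero reduction $\overline{H}\in k(w)$, and factoring $H$ into linear factors shows that
\begin{equation}\label{eq:reduction}
\ord_{w=\infty}\overline{H}=\#\{\text{poles of $H$ in $D$}\}-\#\{\text{zeros of $H$ in $D$}\}.
\end{equation}
Zeros and poles are always counted with multiplicity.

For $n\geq0$, put $U_n:=\{z\in\Omega\mid|f^n(z)|\leq|s|\}$.
If $|z|>|s|$, then $|f(z)|=|z|^d$; hence $U_{n+1}\subset U_n$.

\begin{Lemma}\label{Lem:discs}
The set $U_n$ is a disjoint union of $d^n$ discs of radius $|s|^{1-n(d-1)}$.
Each of them contains exactly $d$ of the discs forming $U_{n+1}$, and has a coordinate $(X-z_0)/b$ with $z_0,b\in E$ in which these $d$ discs lie in the residue classes $\zeta\in\mu_d$, one in each class.
\end{Lemma}

\begin{proof}
The preimages of $u\in U_0$ under $f$ are the $d$ points $g_\zeta(u):=\zeta s(1+u/s^d)^{1/d}$ with $\zeta\in\mu_d$, where the root is given by the binomial series.
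This series shows that
\[
g_\zeta(u)-g_\zeta(u')=\frac{\zeta s^{1-d}}{d}(u-u')(1+\epsilon)\quad\text{with }|\epsilon|<1.
\]
The discs $|z-\zeta s|\leq|s|^{2-d}$ are disjoint, and $f$ maps them into $U_0$.
Hence $g_\zeta$ is a bijection from $U_0$ onto the corresponding disc, and it multiplies all distances by $|s|^{1-d}$.

It follows that $U_n$ is the disjoint union of the discs $g(U_0)$, where $g$ runs through the compositions of $n$ of the maps $g_\zeta$.
For each such $g$ there is $\lambda\in E$ with $|\lambda|=|s|^{-n(d-1)}$ and $g(u)-g(u')=\lambda(u-u')(1+\epsilon)$, $|\epsilon|<1$.
Take $z_0:=g(0)$ and $b:=\lambda s$.
The disc $g(g_\zeta(U_0))$ contains $g(\zeta s)$, which lies in the residue class $\zeta$.
\end{proof}

We call the discs of Lemma \ref{Lem:discs} the \textit{dynamical discs of level $n$}.
The $d$ dynamical discs of level $n+1$ inside one of level $n$ are its \textit{children}.

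The \textit{filled Julia set} $\KK:=\bigcap_nU_n$ is stable under $f$ and contains every preperiodic point.
For $z\in U_0$, let $\ell(z)$ be the largest $n$ with $z\in U_n$; we put $\ell(z):=\infty$ if $z\in\KK$, and $d^{-\infty}:=0$.
The \textit{escape rate}
\[
G(z):=\lim_{n\to\infty}d^{-n}\log\max(1,|f^n(z)|)
\]
is invariant under $\mu_d$ and vanishes exactly on $\KK$.
Since $G(z)=\log|z|$ for $|z|>|s|$ and $G\circ f=dG$, we have
\begin{equation}\label{eq:G}
G(z)>1\quad(z\notin U_0),\qquad G(z)\geq d^{-\ell(z)-1}\quad(z\in U_0).
\end{equation}

For $x\in\Omega$ algebraic over $F$, we put
\[
m(x):=[F(x):F]\,\hh_f(x)=\lim_{n\to\infty}d^{-n}\deg_{F(x)}f^n(x).
\]
The last assertion of the following lemma is a special case of Benedetto's theorem (\cite{Ben05}).

\begin{Lemma}\label{Lem:height}
Let $x\in\Omega$ be algebraic over $F$, and let $C\subset\Omega$ be its set of conjugates over $F$.
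\begin{enumerate}
\item If $x$ is not integral over $k[t]$, then $m(x)\geq1$.
\item If $x$ is integral over $k[t]$, then $\sum_{\alpha\in C}G(\alpha)=d\,m(x)$.
\item If $m(x)=0$, then $x$ is preperiodic.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $x$ has a pole at a place of $F(x)$ where $t$ is regular, then $f^n(x)$ has a pole of order at least $d^n$ there. This proves (1).

If $x$ is integral, then all poles of $y=f^n(x)$ lie above $t=\infty$.
Thus $d\deg_{F(x)}y=\sum_\iota\log\max(1,|\iota y|)$, where $\iota$ runs through the $F$-embeddings of $F(x)$ into $\Omega$. This proves (2).

If $m(x)=0$, then $x$ is integral and $C\subset\KK$.
There are finitely many dynamical discs of level $2$, so we can find $n<n'$ such that $\iota f^n(x)$ and $\iota f^{n'}(x)$ lie in the same one for every $\iota$.
These discs have radius less than $1$.
Hence the norm of $f^n(x)-f^{n'}(x)$ is an element of $k[t]$ of absolute value less than $1$, and so it is zero.
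\end{proof}

\section{Formulation and examples of weight functions}\label{Sec:weights}

We now introduce the linear combinations of conjugacy classes on which the proof operates.
After giving two examples, we construct a rational function which serves as a substitute for $-\sum_\alpha\nu(\alpha)\log(X-\alpha)$.

\subsection{Weight functions and their power sums}

\begin{Definition}
A \textit{weight function} is a map $\nu:\Omega\to k$ whose support is a finite set of elements integral over $k[t]$, and which is constant on each conjugacy class over $F$.
Its \textit{power sums} and its \textit{mass} are
\[
p_j(\nu):=\sum_\alpha\nu(\alpha)\alpha^j\quad(j\geq0),\qquad
\mass(\nu):=\sum_{\alpha\in\supp\nu}G(\alpha).
\]
If $\nu\neq0$, its \textit{order} is the least $j$ with $p_j(\nu)\neq0$.
For $1\leq a\leq d-1$, we say that $\nu$ is \textit{of type $a$} if $\nu(\zeta\alpha)=\zeta^a\nu(\alpha)$ for all $\zeta\in\mu_d$ and $\alpha\in\Omega$.
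\end{Definition}

The order exists by the non-vanishing of Vandermonde determinants.
The power sums are $k$-linear combinations of traces of integral elements, so they lie in $k[t]$.
If $\nu$ is of type $a$, then $p_j(\nu)=\zeta^{a+j}p_j(\nu)$ for all $\zeta\in\mu_d$, and hence
\begin{equation}\label{eq:type}
p_j(\nu)=0\quad\text{unless }j\equiv-a\pmod d.
\end{equation}
In particular, $p_0(\nu)=0$.
Note that the mass depends only on the support.

\begin{Example}\label{Ex:class}
Let $C$ be the set of conjugates of an element $x$ which is integral over $k[t]$, and let $\mathbf{1}_C$ be its characteristic function.
Each $\zeta C$ is again a conjugacy class, so
\[
\nu_{C,a}(\alpha):=\sum_{\zeta\in\mu_d}\zeta^{-a}\mathbf{1}_C(\zeta\alpha)
\]
is a weight function of type $a$.
Its support is a union of some of the classes $\zeta C$.
By Lemma \ref{Lem:height}, we have
\begin{equation}\label{eq:massC}
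\mass(\nu_{C,a})\leq d^2m(x).
\end{equation}
By Fourier inversion on $\mu_d$, the functions $\nu_{C,1},\dots,\nu_{C,d-1}$ all vanish only if $C$ is stable under $\mu_d$.
\end{Example}

\begin{Example}\label{Ex:preperiodic}
For $n\geq1$ and $1\leq a\leq d-1$, put
\[
\pi_{n,a}(\alpha):=\sum_{\zeta\in\mu_d}\zeta^{-a}\ord_{X=\alpha}\bigl(f^n(X)-\zeta X\bigr).
\]
The polynomials $f^n(X)-\zeta X$ are monic over $k[t]$, and $f^n$ is invariant under $\mu_d$.
Hence $\pi_{n,a}$ is a weight function of type $a$.
Every point $\alpha$ of its support satisfies $f^{n+1}(\alpha)=f(\alpha)$, and so lies in $\KK$.
Since $\sum_\zeta\zeta^{-a}=0$, we have in $\Omega[[1/X]]$
\[
\sum_{j\geq1}\frac{p_j(\pi_{n,a})}{jX^j}
=-\sum_{\zeta\in\mu_d}\zeta^{-a}\log\Bigl(1-\frac{\zeta X}{f^n(X)}\Bigr)
=\sum_{\substack{i\geq1\\ i\equiv a\bmod d}}\frac{d}{i}\Bigl(\frac{X}{f^n(X)}\Bigr)^{i}.
\]
Therefore $\pi_{n,a}$ has order $a(d^n-1)$, and its first non-vanishing power sum is the constant $d(d^n-1)$.
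\end{Example}

\subsection{Terminal discs and the truncated logarithm}\label{SS:H}

Take a weight function $\nu\neq0$ with $p_0(\nu)=0$.
We write $\Sigma$ for its support and $M\geq1$ for its order.
The \textit{weight} of a set $S\subset\Omega$ is $\nu(S):=\sum_{\alpha\in S}\nu(\alpha)$.

\begin{Definition}
A disc is \textit{charged} if one of its residue classes has non-zero weight.
A maximal charged disc is called \textit{terminal}.
A disc is \textit{active} if it is not strictly contained in a terminal disc.
\end{Definition}

\begin{Lemma}\label{Lem:terminal}
The terminal discs are finite in number, pairwise disjoint, and cover $\Sigma$.
Each of them has weight zero.
\end{Lemma}

\begin{proof}
Fix $\alpha\in\Sigma$, put $r_0:=0$, and let $r_1<\dots<r_h$ be the distances from $\alpha$ to the other points of $\Sigma$.
We have $h\geq1$ because $p_0(\nu)=0$.
Consider the discs containing $\alpha$.
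Those of radius less than $r_1$ are charged, and those of radius greater than $r_h$ are not.
If a disc of radius strictly between $r_{i-1}$ and $r_i$ is charged, then the set $|z-\alpha|<r_i$ has non-zero weight, so the disc of radius $r_i$ is also charged.
Hence there is a largest charged disc containing $\alpha$.

As every charged disc meets $\Sigma$, the first assertion follows.
If a terminal disc had non-zero weight, a slightly larger disc would be charged.
\end{proof}

Let $B$ be a terminal disc.
Choose a coordinate on $B$, and let $n_\gamma$ be the weight of the residue class $\gamma\in k$.
We define the \textit{index} of $B$ by
\[
j(B):=\min\Bigl\{j\geq1\Bigm|\sum_{\gamma\in k}n_\gamma\gamma^j\neq0\Bigr\}.
\]
Since $\sum_\gamma n_\gamma=0$, the index does not depend on the coordinate, and the Vandermonde determinant gives
\begin{equation}\label{eq:index}
1\leq j(B)\leq\#\{\gamma\in k\mid n_\gamma\neq0\}-1.
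\end{equation}

Let $z_B$ be the arithmetic mean of the points of $\Sigma\cap B$.
It lies in $B$, because non-zero integers have absolute value $1$.
Fix an integer $J$ which is at least $M$ and at least every $j(B)$, and put
\begin{equation}\label{eq:H}
H:=\sum_{B\text{ terminal}}H_B,\qquad
H_B:=\sum_{j=1}^{J}\frac1j\sum_{\alpha\in B}\nu(\alpha)\Bigl(\frac{\alpha-z_B}{X-z_B}\Bigr)^j.
\end{equation}

\begin{Proposition}\label{Prop:H}
The rational function $H$ has the following properties.
\begin{enumerate}
\item It belongs to $E(X)$, and all its poles lie in terminal discs.
\item At infinity we have $H=M^{-1}p_M(\nu)X^{-M}+O(X^{-M-1})$.
\item If $D$ is an active disc, then $\|H\|_D\leq1$.
\item If $B$ is terminal, then $\|H\|_B=1$, and the number of poles of $H$ in $B$ exceeds the number of its zeros in $B$ by $j(B)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The group $\operatorname{Gal}(\Omega/E)$ acts by isometries and preserves $\nu$.
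It therefore permutes the terminal discs and the functions $H_B$.
This proves (1), as the only possible pole of $H_B$ is $z_B$.

In $\Omega[[1/X]]$ we have
\[
\sum_{j\geq1}\frac1j\Bigl(\frac{\alpha-z_B}{X-z_B}\Bigr)^j
=-\log\frac{X-\alpha}{X-z_B}=\sum_{j\geq1}\frac{\alpha^j-z_B^j}{jX^j}.
\]
Since $\nu(B)=0$, it follows that $H=\sum_{j=1}^Jp_j(\nu)/(jX^j)+O(X^{-J-1})$. This proves (2).

If a disc $D$ is not contained in a terminal disc $B$, then $\|X-z_B\|_D$ exceeds the radius of $B$, so $\|H_B\|_D<1$.
Hence $\|H\|_D<1$ for every active disc $D$ which is not terminal.
If $D=B$ is terminal, take a coordinate $w$ on $B$ vanishing at $z_B$.
Then $\|H\|_B\leq1$ and
\[
\overline{H}=\overline{H_B}=\sum_{j=1}^J\frac{1}{jw^j}\sum_{\gamma\in k}n_\gamma\gamma^j.
\]
This function has a zero of exact order $j(B)$ at $w=\infty$.
Now (3) is proved, and (4) follows from \eqref{eq:reduction}.
\end{proof}

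\section{A Jensen inequality on the tree of dynamical discs}\label{Sec:Jensen}

In this section, we compare the size of $H$ on a dynamical disc with the number of its zeros and poles there.
The outcome is Proposition \ref{Prop:Jensen}, whose error term involves only the points of $\Sigma$ outside $\KK$.
We keep the notation of Section \ref{SS:H} and assume that $\Sigma\subset U_0$.

For a dynamical disc $D$ of level $n$, put
\[
\eta(D):=\#\{\alpha\in\Sigma\cap D\mid\ell(\alpha)=n\},\qquad
\rho(D):=\sum_{\alpha\in\Sigma\cap D}d^{\,n-\ell(\alpha)}.
\]
Thus $\eta(D)$ counts the points of $\Sigma\cap D$ that lie in no child of $D$.
The definitions and \eqref{eq:G} give
\begin{equation}\label{eq:rho}
\rho(D)=\eta(D)+\frac1d\sum_{D'\text{ child of }D}\rho(D'),\qquad
\rho(U_0)\leq d\mass(\nu).
\end{equation}
We further put
\begin{align*}
N(D)&:=-\log\|H\|_D,\\
P(D)&:=\#\{\text{poles of $H$ in $D$}\}-\#\{\text{zeros of $H$ in $D$}\},\\
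\Phi(D)&:=N(D)-P(D).
\end{align*}
These three numbers are integers, since $H\in E(X)$ and $D$ has a coordinate defined over $E$.
If $D$ is active, then $N(D)\geq0$.

Let $D'$ be an active child of $D$, and let $R$ be the residue class of $D$ containing it.
We write $Z(D')$ for the multiset of zeros of $H$ in $R\setminus D'$ that lie in no terminal disc, and we put
\[
Q(D'):=P(D')-\#Z(D').
\]

\begin{Lemma}\label{Lem:step}
Let $D$ be an active dynamical disc which is not terminal.
\begin{enumerate}
\item We have $P(D)\leq\eta(D)+\sum_{D'}Q(D')$, where $D'$ runs through the active children of $D$.
\item For every active child $D'$, we have
\[
N(D)\geq N(D')+(d-1)Q(D')\geq\Phi(D')+d\,Q(D').
\]
\item If $\eta(D)=0$, then every child $D'$ is active and satisfies
\[
N(D)\leq N(D')+(d-1)P(D').
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Every terminal disc meeting $D$ is strictly contained in $D$.
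Let $\mathcal{B}$ be the set of those which are not contained in a child of $D$.
A disc $B\in\mathcal{B}$ lies in one residue class of $D$, so it meets at most one child.
It then strictly contains this child, which therefore lies in a single residue class of $B$.
All points of $\Sigma$ in the remaining residue classes of $B$ are counted by $\eta(D)$.
Hence \eqref{eq:index} gives
\begin{equation}\label{eq:sumj}
\sum_{B\in\mathcal{B}}j(B)\leq\eta(D).
\end{equation}
A child is inactive exactly when it meets a member of $\mathcal{B}$, and an inactive child contains no terminal disc.
In particular, if $\eta(D)=0$, then $\mathcal{B}$ is empty and all children are active.

The disc $D$ is the disjoint union of its active children, the members of $\mathcal{B}$, and a remaining set.
The remaining set contains no pole of $H$, and it contains the pairwise disjoint multisets $Z(D')$.
Thus (1) follows from Proposition \ref{Prop:H}(4) and \eqref{eq:sumj}.

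Now fix an active child $D'$ with residue class $R$, and put
\[
\tau(z):=\log\|X-z\|_D-\log\|X-z\|_{D'}.
\]
We have $0\leq\tau\leq d-1$, with $\tau=d-1$ on $D'$ and $\tau=0$ outside $R$.
Moreover, $\tau$ is constant on every disc disjoint from $D'$.
The difference $N(D)-N(D')$ is the sum of $\tau$ over the poles of $H$ minus its sum over the zeros.
Hence
\[
N(D)-N(D')=(d-1)P(D')+\sum_{B\in\mathcal{B}}j(B)\tau(z_B)-\sum_{z\in Z(D')}\tau(z).
\]
This yields (3) and the first inequality of (2).
The second one holds because $P(D')\geq Q(D')$.
\end{proof}

\begin{Proposition}\label{Prop:Jensen}
Every active dynamical disc $D$ satisfies
\[
\Phi(D)\geq-(d-1)-\rho(D).
\]
\end{Proposition}

\begin{proof}
We use descending induction on the level.
If the level is so large that $D$ has smaller radius than every terminal disc, then $D$ is disjoint from all of them.
In this case $P(D)\leq0\leq N(D)$.

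Suppose that $D$ is terminal.
At most $d+\eta(D)$ of its residue classes meet $\Sigma$, so \eqref{eq:index} gives $\Phi(D)=-j(D)\geq-(d-1)-\eta(D)$.
This suffices, since $\eta(D)\leq\rho(D)$.

Suppose that $D$ is not terminal, and let $D_1,\dots,D_d$ be its children.
Put $(\Phi_i,Q_i):=(\Phi(D_i),Q(D_i))$ if $D_i$ is active, and $(\Phi_i,Q_i):=(0,0)$ otherwise.
In both cases we have $N(D)\geq\Phi_i+dQ_i$ and $\Phi_i\geq-(d-1)-\rho(D_i)$.
Averaging over $i$ and using Lemma \ref{Lem:step}(1), we obtain
\[
N(D)\geq-(d-1)-\frac1d\sum_{i=1}^d\rho(D_i)+P(D)-\eta(D).
\]
By \eqref{eq:rho}, this is the desired inequality.
\end{proof}

When $\rho$ is small, the integrality of $\Phi$ removes the error term altogether.
We call a dynamical disc $D$ \textit{regular} if $\rho<1/d$ holds for $D$ and for every dynamical disc containing $D$.
A regular disc has $\eta(D)=0$.

\begin{Corollary}\label{Cor:regular}
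Let $D$ be a regular active dynamical disc which is not terminal.
Then all children $D'$ of $D$ are active, we have $P(D)\leq\sum_{D'}Q(D')$, and each child satisfies
\[
\Phi(D')\geq-(d-1),\qquad d\,Q(D')\leq N(D)+d-1.
\]
\end{Corollary}

\begin{proof}
The first two assertions follow from Lemma \ref{Lem:step}, as $\eta(D)=0$.
By \eqref{eq:rho} we have $\rho(D')\leq d\rho(D)<1$.
Hence Proposition \ref{Prop:Jensen} shows that the integer $\Phi(D')$ is greater than $-d$.
The last inequality now follows from Lemma \ref{Lem:step}(2).
\end{proof}

\section{The first non-vanishing power sum}\label{Sec:order}

The goal of this section is the following theorem, which says that a weight function of small mass begins like one of those in Example \ref{Ex:preperiodic}.

\begin{Theorem}\label{Thm:order}
Let $\nu\neq0$ be a weight function of type $a$ with $\mass(\nu)<d^{-3}$, and let $M$ be its order.
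Then $p_M(\nu)\in k$, and $M=a(d^n-1)$ for some $n\geq1$.
\end{Theorem}

We fix such a $\nu$.
By \eqref{eq:G} and \eqref{eq:rho}, we have
\begin{equation}\label{eq:small}
\Sigma\subset U_0,\qquad\rho(U_0)<d^{-2},
\end{equation}
so the results of Section \ref{Sec:Jensen} apply.
For $i\geq0$, put
\[
M_i:=\lceil M/d^i\rceil,\qquad r_i:=dM_{i+1}-M_i,\qquad R_i:=r_0+\dots+r_{i-1}.
\]
The sequence $M_i$ is non-increasing and positive, and $M_{i+1}=\lceil M_i/d\rceil$.
Thus $0\leq r_i\leq d-1$, and \eqref{eq:type} gives $r_0=a$.
For every $n\geq0$ we have
\begin{equation}\label{eq:digits}
M=d^nM_n-\sum_{i=0}^{n-1}r_id^i.
\end{equation}
We first examine the disc $U_0$. We then bound $M_n$ from below by descending the tree of dynamical discs, and from above by ascending it.

\begin{Lemma}\label{Lem:root}
The disc $U_0$ is regular and active, and it is not terminal.
Moreover, $N(U_0)\leq M\leq P(U_0)$ and $p_M(\nu)\in k$.
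\end{Lemma}

\begin{proof}
Regularity follows from \eqref{eq:small}.
A disc strictly containing $U_0$ has all of $\Sigma$ in one residue class, so it is not charged.
Hence $U_0$ is active and contains all terminal discs.

Suppose that $U_0$ is terminal, and put $j:=j(U_0)$.
Since $\eta(U_0)=0$, we have $1\leq j\leq d-1$ by \eqref{eq:index}.
Computing the index in the coordinate $X/s$, we find $\log|p_j(\nu)|=j$.
This contradicts \eqref{eq:polynomial}.

By Proposition \ref{Prop:H}(2), the function $H$ has $M$ more poles than zeros in $\Omega$.
All its poles lie in $U_0$, so $P(U_0)\geq M$.
We have $\log\|X-z\|_{U_0}\geq1$ for every $z$, with equality for $z\in U_0$.
Factoring $H$ therefore gives $N(U_0)\leq M-\log|p_M(\nu)|$.
Together with Proposition \ref{Prop:Jensen}, this shows that
\[
\log|p_M(\nu)|\leq-\Phi(U_0)<d.
\]
Thus $p_M(\nu)$ is a non-zero constant by \eqref{eq:polynomial}, and $N(U_0)\leq M$.
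\end{proof}

\begin{Lemma}\label{Lem:descent}
There is an integer $n\geq1$ such that $R_n\leq M_n$ and some regular dynamical disc of level $n$ is terminal.
\end{Lemma}

\begin{proof}
We construct regular active dynamical discs $D_0\supset D_1\supset\cdots$, with $D_i$ of level $i$, such that
\begin{equation}\label{eq:induction}
\begin{gathered}
P(D_i)\geq M_i,\qquad N(D_i)\leq M_i-R_i,\\
R_i\leq d-1,\qquad(1-R_i/d)\,\rho(D_i)\leq\rho(U_0).
\end{gathered}
\end{equation}
By Lemma \ref{Lem:root}, we may take $D_0:=U_0$.

Suppose that $D_i$ has been constructed and is not terminal.
Corollary \ref{Cor:regular} gives $dQ(D')\leq M_i+d-1$ for each child $D'$, that is, $Q(D')\leq M_{i+1}$.
It also gives
\[
\sum_{D'}Q(D')\geq M_i=dM_{i+1}-r_i.
\]
Hence at least $d-r_i$ children satisfy $Q(D')=M_{i+1}$.
Among them, let $D_{i+1}$ be one for which $\rho$ is minimal.

We have $P(D_{i+1})\geq Q(D_{i+1})=M_{i+1}$, and Lemma \ref{Lem:step}(2) yields
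\[
N(D_{i+1})\leq M_i-R_i-(d-1)M_{i+1}=M_{i+1}-R_{i+1}.
\]
Thus $\Phi(D_{i+1})\leq-R_{i+1}$, and Corollary \ref{Cor:regular} shows that $R_{i+1}\leq d-1$.
By \eqref{eq:rho} and the choice of $D_{i+1}$, we have $(1-r_i/d)\rho(D_{i+1})\leq\rho(D_i)$.
Since $1-R_{i+1}/d\leq(1-R_i/d)(1-r_i/d)$, the last inequality of \eqref{eq:induction} holds for $i+1$.
In particular, $\rho(D_{i+1})\leq d\rho(U_0)<1/d$, so $D_{i+1}$ is regular.
This completes the inductive step.

As $P(D_i)\geq1$, each $D_i$ contains a pole of $H$, and hence a terminal disc.
The radii of the $D_i$ tend to zero, so the construction must stop at a terminal disc $D_n$.
We have $n\geq1$ by Lemma \ref{Lem:root}, and $0=N(D_n)\leq M_n-R_n$.
\end{proof}

\begin{Lemma}\label{Lem:ascent}
If a regular dynamical disc $B$ of level $n$ is terminal, then $M_n\leq j(B)$.
\end{Lemma}

\begin{proof}
Put $j:=j(B)$, and let $D_i$ be the dynamical disc of level $i\leq n$ containing $B$.
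We show by descending induction on $i$ that
\[
P(D_i)\leq jd^{\,n-i},\qquad N(D_i)\leq j(d^{\,n-i}-1).
\]
For $i=n$, this is Proposition \ref{Prop:H}(4).
For $i<n$, the disc $D_i$ is regular and active, and it is not terminal.
Lemma \ref{Lem:step}(3) gives
\[
N(D_i)\leq N(D_{i+1})+(d-1)P(D_{i+1})\leq j(d^{\,n-i}-1).
\]
By Corollary \ref{Cor:regular}, every child $D'$ of $D_i$ then satisfies $dQ(D')<jd^{\,n-i}+d$.
As $Q(D')$ is an integer, we get $Q(D')\leq jd^{\,n-i-1}$.
Summing over the children gives $P(D_i)\leq jd^{\,n-i}$.

For $i=0$ we conclude that $M\leq P(U_0)\leq jd^n$, which is the assertion.
\end{proof}

To make the two bounds meet, we apply them also to the conjugate weights.

\begin{proof}[Proof of Theorem \ref{Thm:order}]
Lemma \ref{Lem:root} shows that $p_M(\nu)\in k$.

Since $k$ is algebraically closed, it has a field automorphism $\sigma$ with $\sigma(\zeta)=\zeta^{-1}$ for all $\zeta\in\mu_d$.
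Put $\nu^*:=\sigma\circ\nu$; here $\sigma$ acts on the weights only, and not on the points.
Then $\nu^*$ is a weight function of type $d-a$.
It has the same support, the same terminal discs and the same regular discs as $\nu$.
We mark the quantities attached to $\nu^*$ with an asterisk.

Let $B$ be a regular dynamical disc which is terminal.
As $\eta(B)=0$, only the residue classes $\zeta\in\mu_d$ in the coordinate of Lemma \ref{Lem:discs} meet $\Sigma$.
Thus $j:=j(B)$ satisfies $1\leq j\leq d-1$, and
\[
\sum_{\zeta\in\mu_d}\sigma(n_\zeta)\zeta^{d-j}=\sigma\Bigl(\sum_{\zeta\in\mu_d}n_\zeta\zeta^j\Bigr)\neq0.
\]
Hence $j(B)+j^*(B)\leq d$.

Let $n$ and $n^*$ be the integers given by Lemma \ref{Lem:descent} for $\nu$ and $\nu^*$.
We have
\begin{equation}\label{eq:lower}
M_n\geq R_n\geq r_0=a,\qquad M^*_{n^*}\geq R^*_{n^*}\geq r^*_0=d-a.
\end{equation}
Put $l:=\min(n,n^*)$, and take a regular terminal dynamical disc $B$ of level $l$.
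Lemma \ref{Lem:ascent} gives
\[
M_n+M^*_{n^*}\leq M_l+M^*_l\leq j(B)+j^*(B)\leq d.
\]
Therefore all inequalities in \eqref{eq:lower} are equalities.
This means that $M_n=r_0=a$ and $r_1=\dots=r_{n-1}=0$, and \eqref{eq:digits} becomes $M=a(d^n-1)$.
\end{proof}

\section{Conclusions}\label{Sec:conclusions}

We now combine Theorem \ref{Thm:order} with Example \ref{Ex:preperiodic} to prove Theorem \ref{Thm:main}.
We then record some consequences and indicate the questions that remain.

\subsection{Proof of the height bound and its consequences}

\begin{Proposition}\label{Prop:gap}
Let $\nu$ be a weight function of type $a$.
If $\mass(\nu)<d^{-3}$, then $\supp\nu\subset\KK$.
\end{Proposition}

\begin{proof}
Let $V$ be the $k$-linear span of the functions $\pi_{n,a}$ with $n\geq1$.
Every $\pi\in V$ is supported in $\KK$, so $\nu-\pi$ is a weight function of type $a$ with the same mass as $\nu$.
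If $\nu\in V$, there is nothing to prove; we assume that $\nu\notin V$.

For each $\pi\in V$, Theorem \ref{Thm:order} shows that $\nu-\pi$ has order $a(d^n-1)$ for some $n\geq1$, and that its first non-vanishing power sum lies in $k$.
By Example \ref{Ex:preperiodic}, subtracting a constant multiple of $\pi_{n,a}$ increases the order.
Hence the orders of the functions $\nu-\pi$ are unbounded.

Given $g\in\Omega[X]$, choose $\pi\in V$ such that the order of $\nu-\pi$ exceeds $\deg g$.
The values of $\pi$ have absolute value at most $1$, so
\[
\Bigl|\sum_\alpha\nu(\alpha)g(\alpha)\Bigr|=\Bigl|\sum_\alpha\pi(\alpha)g(\alpha)\Bigr|\leq\sup_{z\in\KK}|g(z)|.
\]
Now fix $\alpha_0\in\supp\nu$, and let $g_0$ be the product of $X-\alpha$ over the other points $\alpha$ of the support.
Taking $g:=g_0\cdot f^n$, we obtain
\[
|g_0(\alpha_0)|\,|f^n(\alpha_0)|\leq|s|\sup_{z\in\KK}|g_0(z)|\qquad(n\geq0).
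\]
Thus the orbit of $\alpha_0$ is bounded, that is, $\alpha_0\in\KK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
As $c\notin k$, we may identify $k(c)$ with $F$ by $t=c$; then $K$ is a finite extension of $F$.
For $x\in K^{\mathrm{alg}}$ we have
\[
[K(x):K]\,\hh_f(x)=\lim_{n\to\infty}d^{-n}\deg_{K(x)}f^n(x)=[K(x):F(x)]\,m(x).
\]
It therefore suffices to show that $m(x)\geq d^{-5}$ for every wandering $x\in\Omega$ which is algebraic over $F$.

Suppose not, and choose a wandering $x$ with $m(x)<d^{-5}$ and with $[F(x):F]$ minimal.
By Lemma \ref{Lem:height}(1), the point $x$ is integral over $k[t]$.
It is non-zero, because $m(0)=1/d$.
Let $C$ be its set of conjugates.

If $C$ were stable under $\mu_d$, then $f(x)=x^d+t$ would have exactly $\#C/d$ conjugates.
We would then have $m(f(x))=m(x)$, contrary to the minimality of the degree.
Hence, by Example \ref{Ex:class}, we have $\nu_{C,a}\neq0$ for some $a$.

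By \eqref{eq:massC}, the mass of $\nu_{C,a}$ is less than $d^{-3}$, so Proposition \ref{Prop:gap} shows that its support lies in $\KK$.
This support contains $\zeta C$ for some $\zeta\in\mu_d$.
Since $G$ is invariant under $\mu_d$, it vanishes on $C$.
Lemma \ref{Lem:height} now shows that $m(x)=0$ and that $x$ is preperiodic, a contradiction.
\end{proof}

In the following corollaries, $K$ is as in Theorem \ref{Thm:main}.

\begin{Corollary}\label{Cor:unicritical}
Let $f\in K[X]$ be a non-isotrivial unicritical polynomial of degree $d\geq2$.
Then every wandering $x\in K^{\mathrm{alg}}$ satisfies
\[
\hh_f(x)\geq\frac{1}{(d-1)d^5\,[K(x):K]}.
\]
In particular, \eqref{eq:Lehmer} holds with $C=1/32$ for every non-isotrivial quadratic polynomial over $K$.
\end{Corollary}

\begin{proof}
Write $f=u(X-\gamma)^d+v$ with $u,v,\gamma\in K$.
Choose $\lambda$ with $\lambda^{d-1}=u$, and put $L:=K(\lambda,x)$.
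The map $X\mapsto\lambda(X-\gamma)$ conjugates $f$ to $X^d+c$ with $c=\lambda(v-\gamma)$, and it changes $\deg_L$ by a bounded amount.
Since $f$ is non-isotrivial, we have $c\notin k$.
Theorem \ref{Thm:main} over $L$ therefore gives
\[
[L:K]\,\hh_f(x)=\lim_{n\to\infty}d^{-n}\deg_Lf^n(x)\geq d^{-5}.
\]
It remains to note that $[L:K]\leq(d-1)[K(x):K]$.
\end{proof}

Because the constant does not involve $K$, Theorem \ref{Thm:main} also gives a uniform rate of degree growth in all algebraic families, whatever the genus of the base curve.

\begin{Corollary}
Take $c\in K\setminus k$, put $f:=X^d+c$, and let $x\in K$ be wandering.
Then
\[
\deg_Kf^n(x)\geq d^{\,n-5}-\frac{\deg_Kc}{d-1}\qquad(n\geq0).
\]
\end{Corollary}

\begin{proof}
For $y\in K$ we have $\deg_Kf(y)\leq d\deg_Ky+\deg_Kc$.
Iterating, we obtain $\hh_f(y)\leq\deg_Ky+\deg_Kc/(d-1)$.
We apply this to $y=f^n(x)$, whose height is at least $d^{\,n-5}$.
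\end{proof}

The next corollary is a quantitative form of eventual stability.
For earlier results on the eventual stability of $X^d+c$ over function fields, see \cite{HJM15}, where the base point is $0$, and \cite{BDG21}, where $d$ is a prime power.

\begin{Corollary}
Take $c\in K\setminus k$, put $f:=X^d+c$, and let $b\in K$ be wandering.
Then every irreducible factor of $f^n(X)-b$ over $K$ has degree at least $d^{\,n-5}/\hh_f(b)$.
In particular, for every $n$ there are at most $d^5\,\hh_f(b)$ irreducible factors, counted with multiplicity.
\end{Corollary}

\begin{proof}
Every root of $f^n(X)-b$ is wandering and has height $d^{-n}\hh_f(b)$, so Theorem \ref{Thm:main} gives the bound for its degree.
\end{proof}

\subsection{Future research}

One would like to prove \eqref{eq:Lehmer} for all non-isotrivial polynomials over $K$.
Our proof depends on an exact agreement between the power sums permitted by Theorem \ref{Thm:order} and those supplied by preperiodic points.
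This agreement uses both the symmetry under $\mu_d$ and the reduction to the single parameter $t$, and we do not know what should replace it in general.

A second question concerns positive characteristic, where the logarithm in \eqref{eq:H} is not available.
The Carlitz module over $\mathbb{F}_2[\theta]$ is given by the quadratic polynomial $X^2+\theta X$, so an analogue of Theorem \ref{Thm:order} in that setting would bear on the Lehmer problem posed by Denis in \cite{Den92}.

Finally, we have not tried to optimize the constant $d^{-5}$, and the best constant is unknown even for $d=2$.

\end{document}
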